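\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title{On first passage sets of the three-dimensional Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the first passage set of the continuum Gaussian free field (GFF) in dimension three. There is exactly one law for a local set on which the field is a positive measure filling the set, and outside of which the field has zero boundary values. No lattice, connectivity or symmetry assumption is needed. Uniqueness follows from a general principle: a mixture of free fields, each pinned on a set and shifted by a positive measure filling that set, determines the mixing law. We also recover the mass from the set, as an explicit $5/2$-dimensional content.
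\end{abstract}

\maketitle

\section{Introduction}

Local sets \cite{SS} are the random closed sets along which the continuum Gaussian free field (GFF) can be cut without losing its Markov property. In the plane, each of the important local sets is singled out by a few properties. To identify a scaling limit, or to show that two constructions agree, it is then enough to check these properties.

One such set is the first passage set of Aru, Lupu and Sep\'ulveda \cite{ALS1,ALS2}. Informally, it consists of the points that can be reached from the boundary without going below a given level. It has zero Lebesgue measure, but it is not thin: the field restricted to it is a non-zero positive measure.

Non-thin local sets of zero volume also exist in dimension three. Sep\'ulveda \cite{Sep} proved that local sets of upper Minkowski dimension smaller than $5/2$ are thin, and that this threshold is sharp. His examples are built from dyadic cubes and depend on the grid. Canonical objects at the threshold come from the sign clusters of the GFF on metric graphs \cite{Lup,LW}, which Werner \cite{W1} conjectured to converge for $3\le d\le5$. Cai and Ding \cite{CD2} recently proved that they do, and that the limit is conformally invariant. Its dimension is $1+d/2$ \cite{CD2,DPR}. The limit is obtained by comparing lattice models with different meshes. Cai and Ding ask for an explicit characterisation of it, and suggest that the Markov property and conformal invariance might provide one. To our knowledge, no characterisation is available.

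In this paper we give one for the first passage set in dimension three, that is, for the union of the clusters attached to the boundary. Its law is determined by the Markov property, the positivity of the mass and a non-degeneracy condition. Conformal covariance is a consequence, not an assumption. Our proofs do not use the results of \cite{CD2,DPR}.

\subsection{Definition of first passage sets}
Throughout, $D\subset\R^3$ is a bounded open set, $\Gamma$ is a GFF in $D$ with zero boundary values, and $u$ is a positive harmonic function in a neighbourhood of $\overline D$, for instance a constant. Closed sets and supports are taken relative to $D$.

A random closed set $A$ is \emph{local} if $\Gamma=\Gamma_A+\Gamma^A$, where $\Gamma_A$ is a harmonic function $h_A$ off $A$ and, given $(A,\Gamma_A)$, the field $\Gamma^A$ is a GFF in $D\setminus A$ with zero boundary values. For a first passage set we want $\Gamma_A+u$ to be a positive measure on $A$. We also want $A$ to have no massless part that Brownian motion can see. Recall that a point is \emph{regular} for a Borel set $E$ if Brownian motion started there hits $E$ immediately.

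\begin{defi}
Let $\nu$ be a positive Radon measure on $D$ with support $A$. We say that $\nu$ \emph{fills} $A$ if $\nu$ charges no polar set and if, for every Borel set $E$ with $\nu(D\setminus E)=0$, all points of $A$ outside a polar set are regular for $E$.
\end{defi}

In other words, $A$ is also the support of $\nu$ in the sense of potential theory. A mild lower bound on the mass of balls is enough for this (Lemma \ref{criterion}).

\begin{defi}[First passage set]\label{def}
A random closed set $A$ is a first passage set of $\Gamma+u$ if
\begin{enumerate}[\rm(a)]
\item $A$ is a local set of $\Gamma$;
\item $\nu:=\Gamma_A+u$ is a positive measure with support $A$, so that $h_A=-u$;
\item $\nu$ fills $A$.
\end{enumerate}
\end{defi}

Thus $\Gamma+u=\nu+\Gamma^A$. Since $h_A$ is bounded and $\E[\nu]=u\,dx$, a first passage set is not thin.

\subsection{Results}
Our main result is the following.

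\begin{thm}\label{main}
For every $D$ and $u$:
\begin{enumerate}[\rm(1)]
\item There exists a first passage set of $\Gamma+u$.
\item The law of $(\Gamma,A,\nu)$ is the same for all first passage sets of $\Gamma+u$.
\end{enumerate}
\end{thm}

Statement (2) is the main contribution. It is a special case of a theorem in which the total field need not be Gaussian. For a deterministic measure $\nu$ with support $A$, let $\P_\nu$ be the law of $\nu+\Gamma^A$. Let $C_c^+$ be the set of non-negative continuous functions with compact support in $D$.

\begin{thm}\label{mix}
Let $\pi$ and $\pi'$ be finite measures carried by the positive Radon measures on $D$ that fill their support. Assume that $e^{\nu(g)}$ is integrable under $\pi$ and $\pi'$ for all $g\in C_c^+$. If
\[\int\P_\nu\,\pi(d\nu)=\int\P_\nu\,\pi'(d\nu),\]
then $\pi=\pi'$.
\end{thm}

As in the plane, the characterisation yields symmetries and convergence at once.

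\begin{cor}\label{cor}
Let $(A,\nu)$ be the first passage set of $\Gamma+u$ in $D$, with its mass.
\begin{enumerate}[\rm(1)]
\item Let $\Theta$ be a M\"obius map that is finite on $\overline D$, with conformal factor $|\Theta'|$. Then $(\Theta(A),\Theta_*(|\Theta'|^{5/2}\nu))$ has the law of the first passage set in $\Theta(D)$ for the function $(|\Theta'|^{-1/2}u)\circ\Theta^{-1}$.
\item The metric graph first passage set on $\eps\Z^3$ and the field on it (see Section \ref{metric}) converge jointly in law to $(A,\nu)$ as $\eps\to0$.
\end{enumerate}
\end{cor}

For this particular set in $d=3$, this is an independent route to convergence and covariance statements of the kind proved in \cite{CD2}.

Finally, the set determines its mass. The Green's function of $-\Delta$ in an open set $U$ satisfies
\[4\pi G_U(x,y)=|x-y|^{-1}-R_U(x)^{-1}+o(1)\qquad\text{as }y\to x.\]
The number $R_U(x)$ is called the harmonic radius. It is the three-dimensional counterpart of the conformal radius.

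\begin{thm}\label{content}
Let $A$ satisfy {\rm(a)} and {\rm(b)}. Then $A$ has zero Lebesgue measure and, for all $g\in C_c^+$,
\[\nu(g)=\lim_{r\to0}\frac1{\sqrt{8r}}\int_{D\setminus A}g(x)\,\1_{\{R_{D\setminus A}(x)<r\}}\,dx\qquad\text{in probability.}\]
\end{thm}

The planar version of this formula, with a logarithmic gauge, was proved in \cite{ALS1} using multiplicative chaos, which has no analogue for the three-dimensional GFF.

The planar proof of uniqueness is pathwise: two first passage sets of the same field are shown to coincide. The abundance of pivotal edges on $\Z^3$ \cite{CD1} makes this doubtful in dimension three, so we argue in law. We build a statistic of the field which knows nothing about $\nu$, but whose conditional mean given $\nu$ is close to $G_{D\setminus A}f$. It comes from an exploration that observes the field through noise and grows a soft version of a \emph{negative} cluster, with a hardness parameter $\gamma$. This exploration is repelled by $A$ at least as strongly as Brownian motion killed at rate $\gamma\nu$, and at most as strongly as Brownian motion killed on $A$. By (c), the two bounds meet as $\gamma\to\infty$.

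Proving uniqueness in law with a dual process is a classical idea, see for instance \cite{Myt}. Our exploration borrows from stochastic localisation \cite{Eld} and from toppling procedures for sandpiles \cite{FLP}, and it resembles the spatial epidemics of \cite{LPZ}. For existence we use Eisenbaum's isomorphism \cite{Eis}, in the spirit of the switching identity of \cite{W2}. The lower bounds on mass that we need there are related to those of \cite{DPR}.

After some preliminaries, we construct a first passage set in Section \ref{exist}. We prove uniqueness in Section \ref{unique} and Theorem \ref{content} in Section \ref{mass}. We end with comments on the axioms and on what remains open.

\section{Preliminaries}

We write $B(x,r)$ for closed balls in the supremum norm, and measure distances to $D^c$ in that norm. Constants $c,C$ may depend on $D$, $u$ and the test functions, but never on the mesh.

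\subsection{GFF and potential theory}
For an open set $U\subset D$, we extend $G_U$ by zero and regard it also as an operator and as a bilinear form on $L^2(D)$. Then
\begin{equation}\label{var}
G_U(f,f)=\max_{w\in H^1_0(U)}\big\{2(f,w)-\|\nabla w\|^2\big\}.
\end{equation}
The $j$-th eigenvalue of $G_U$ is at most $Cj^{-2/3}$, so $G_U$ is Hilbert--Schmidt.

Fields are processes indexed by the continuous functions with compact support in $D$. A finite measure on fields is determined by the integrals of $e^{-\phi(f)}$, $f\in C_c^+$, when these are finite. Indeed, they give the Laplace transform of $(\phi(f_1),\dots,\phi(f_m))$ on an orthant. Put $T=G_D-G_{D\setminus A}$. For a random pair $(A,\nu)$, it follows that $\nu+\Gamma^A$ has the law of $\Gamma+u$ if and only if
\begin{equation}\label{star}
\E\big[\exp\big(-\nu(f)-\tfrac12T(f,f)\big)\big]=e^{-(u,f)}\qquad\text{for all }f\in C_c^+.
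\end{equation}
In that case, Jensen's inequality gives
\begin{equation}\label{subg}
\E\big[e^{\nu(f)}\big]\le\exp\big((u,f)+\tfrac12G_D(f,f)\big)\qquad\text{for all }f\in C_c^+.
\end{equation}

We use the following classical facts \cite{AH,FOT}, where q.e.\ means outside a polar set.
\begin{itemize}
\item Every $w\in H_0^1(D)$ has a Borel version that is finely continuous q.e. We always take this version. A convergent sequence in $H_0^1(D)$ has a subsequence that converges q.e.
\item A function $w\in H^1_0(D)$ belongs to $H_0^1(D\setminus A)$ if and only if it vanishes q.e.\ on $A$.
\item A positive element of $H^{-1}(D)$ is a Radon measure that charges no polar set, and it acts on $H_0^1(D)$ by integration.
\item (Wiener's test.) A point $x$ is regular for $E$ if and only if $\sum_k2^k\capa(E\cap B(x,2^{-k}))=\infty$.
\end{itemize}

For $\gamma>0$, define
\[Q_\gamma(f)=\sup\Big\{2(f,w)-\|\nabla w\|^2-\gamma\int w^2d\nu\Big\},\]
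where the supremum is over Lipschitz functions $w$ with compact support in $D$. If $\nu$ is carried by $A$, then $G_{D\setminus A}(f,f)\le Q_\gamma(f)\le G_D(f,f)$.

\begin{lema}\label{penal}
Suppose that $\nu$ fills $A$. Then every $w\in H_0^1(D)$ that vanishes $\nu$-a.e.\ belongs to $H_0^1(D\setminus A)$. Moreover, $Q_\gamma(f)\to G_{D\setminus A}(f,f)$ as $\gamma\to\infty$.
\end{lema}

\begin{proof}
The set $\{w=0\}$ carries $\nu$, so q.e.\ point of $A$ is regular for it. By fine continuity, $w=0$ q.e.\ on $A$. This proves the first claim.

Let $w_\gamma$ be within $1/\gamma$ of the supremum defining $Q_\gamma(f)$. Then $\|\nabla w_\gamma\|^2+\gamma\int w_\gamma^2d\nu$ is bounded. Let $w$ be a weak limit in $H^1_0(D)$ along some sequence $\gamma\to\infty$. Suitable convex combinations converge to $w$ strongly and q.e., and to $0$ in $L^2(\nu)$. Hence $w=0$ $\nu$-a.e., so $w\in H_0^1(D\setminus A)$. As $Q_\gamma(f)$ is monotone in $\gamma$, we get $\lim Q_\gamma(f)\le2(f,w)-\|\nabla w\|^2\le G_{D\setminus A}(f,f)$.
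\end{proof}

\begin{lema}\label{criterion}
Let $\nu$ be a random measure satisfying \eqref{subg}. Suppose that almost surely, for every $x$ in its support,
\begin{equation}\label{wiener}
\sum_k k^{-1/2}\,2^{5k/2}\,\nu(B(x,2^{-k}))=\infty.
\end{equation}
Then $\nu$ almost surely fills its support.
\end{lema}

\begin{proof}
A bump function $f$ of height one and width $r$ has $G_D(f,f)\le Cr^5$. Apply \eqref{subg} to multiples of such functions, centred on a grid. By the Borel--Cantelli lemma, almost surely
\[\nu(B(x,2^{-k}))\le C\sqrt k\,2^{-5k/2}\]
for all large $k$, uniformly for $x$ in a given compact subset of $D$. So the Newtonian potential of the restriction of $\nu$ to $B(x,2^{-k})$ is at most $C\sqrt k\,2^{-3k/2}$. In particular, $\nu$ charges no polar set. Moreover, if $E$ carries $\nu$, then
\[\capa(E\cap B(x,2^{-k}))\ge ck^{-1/2}2^{3k/2}\nu(B(x,2^{-k})).\]
Wiener's test concludes the proof.
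\end{proof}

\subsection{Lattice approximation}
Cut each cube of $\eps\Z^3$ into six simplices according to the order of the three coordinates. Let $\chi_x$ be the continuous function, affine on each simplex, that equals $1$ at the site $x$ and $0$ at all other sites. For an open set $U$, let $V(U)$ be the set of sites $x$ such that the closed support of $\chi_x$ lies in $U$. Put $V=V(D)$.

We equip $\R^V$ with the product $\la v,w\ra=\eps^3\sum_xv_xw_x$. Adjoints, covariance operators and kernels all refer to this product. Define
\[Iv=\sum_{x\in V}v_x\chi_x,\qquad(P\phi)_x=\eps^{-3}\phi(\chi_x),\qquad M=PI.\]
The operators $I$ and $P$ are adjoint and preserve positivity. They are contractions because $(Iv)^2\le I(v^2)$.

Let $-L$ be the nearest-neighbour Laplacian on $V$ with zero boundary values, so that $(Lv)_x=\eps^{-2}\sum_{y\sim x}(v_x-v_y)$. On each simplex, the partial derivatives of $Iv$ are difference quotients along lattice edges. It follows that $\|\nabla Iv\|^2=\la v,Lv\ra$. Since $\la v,(1-M)v\ra=\int(I(v^2)-(Iv)^2)$, we also get
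\begin{equation}\label{massmat}
0\le(1-M)^2\le1-M\le C\eps^2L
\end{equation}
as quadratic forms.

For $F\subset V$ and $\kappa\in\R_+^V$, let $G_{F,\kappa}$ be the inverse of $L+\kappa$ on $V\setminus F$, extended by zero. We write $G_F=G_{F,0}$ and $G=L^{-1}$. This is the Green's operator of random walk killed on $F$ and at rate $\kappa$. Its entries are non-negative. It decreases in $F$ and in $\kappa$, and
\begin{equation}\label{mono}
G_{F,\kappa}\le(L+\kappa+\mu)^{-1}\qquad\text{if $\mu\ge0$ is supported on $F$.}
\end{equation}
These comparisons hold both entrywise and as quadratic forms. Finally, $G(x,y)\le C/(|x-y|\vee\eps)$, so
\begin{equation}\label{l2}
\eps^3\sum_yG(x,y)^2\le C.
\end{equation}

\begin{lema}\label{fem}
Let $U\subset D$ be open, $F=V\setminus V(U)$ and $f,g\in L^2(D)$. Then $IG_FP\le G_U$ as quadratic forms. As $\eps\to0$,
\[\la Pg,G_FPf\ra\to G_U(f,g),\qquad\|PG_Uf-G_FPf\|\to0,\qquad\|PG_UI-G_F\|_{\HS}\to0.\]
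\end{lema}

\begin{proof}
The number $\la Pf,G_FPf\ra$ is the maximum in \eqref{var} over the span of the $\chi_x$, $x\in V(U)$. These spaces approximate every smooth function with compact support in $U$. So $S=G_U-IG_FP$ satisfies $0\le S\le G_U$ and $(f,Sf)\to0$ for each $f$. If $(\lambda_j,f_j)$ are the eigenpairs of $G_U$, dominated convergence gives
\[\|S\|_{\HS}^2\le\tr(SG_U)=\sum_j\lambda_j(f_j,Sf_j)\to0.\]
This proves the first limit. It also shows that $PG_Uf-MG_FPf\to0$ and $\|PG_UI-MG_FM\|_{\HS}\to0$. To remove the factors $M$, use \eqref{massmat} and $G_FLG_F=G_F$:
\begin{equation}\label{removeM}
\|(1-M)G_FPf\|^2\le C\eps^2G_D(f,f),\qquad\|(1-M)G_F\|_{\HS}^2\le C\eps^2\tr G_F\le C\eps.
\end{equation}
\end{proof}

Note that \eqref{removeM} holds for every $F\subset V$.

\subsection{A bound for Gaussian vectors}

\begin{lema}\label{tv}
Consider two Gaussian laws on a Euclidean space, with means $m_1,m_2$ and covariances $\Sigma_1,\Sigma_2\ge K^{-1}$. Their total variation distance is at most $2K\|\Sigma_1-\Sigma_2\|_{\HS}+\sqrt K\|m_1-m_2\|$.
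\end{lema}

\begin{proof}
We may assume that $K\|\Sigma_1-\Sigma_2\|_{\HS}\le1/2$. Then the eigenvalues $t_j$ of $\Sigma_2^{-1/2}(\Sigma_1-\Sigma_2)\Sigma_2^{-1/2}$ satisfy $\sum t_j^2\le K^2\|\Sigma_1-\Sigma_2\|_{\HS}^2\le1/4$. Twice the relative entropy equals
\[\sum_j(t_j-\log(1+t_j))+\|\Sigma_2^{-1/2}(m_1-m_2)\|^2\le\sum_jt_j^2+K\|m_1-m_2\|^2.\]
Now apply Pinsker's inequality.
\end{proof}

\section{Construction of a first passage set (proof of (1))}\label{exist}

We take a subsequential limit of metric graph first passage sets. The difficulty is to show that no point of the limit is short of mass. We first show this for points sampled according to the mass, and then pass to all points.

\subsection{The metric graph}\label{metric}
Let $\partial V$ be the set of sites outside $V$ that have a neighbour in $V$. Replace each edge with an endpoint in $V$ by an interval of length $1/\eps$, its resistance. Let $\varphi$ be the GFF on this metric graph with boundary values $u$ on $\partial V$. On $V$ it has covariance $G$, and its mean $u^\eps$ is the discrete harmonic extension of these boundary values. By Taylor's formula and the maximum principle, $|u^\eps-u|\le C\eps^2$. On the edges, $\varphi$ is interpolated by Brownian bridges.

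The metric graph first passage set $\mathcal A$ is the closure of the union of the components of $\{\varphi\ne0\}$ that meet $\partial V$ \cite{LW}. Put
\[F=\mathcal A\cap V,\qquad a=\varphi\1_F\in\R_+^V,\qquad\nu^\eps=\eps^3\sum_xa_x\delta_x.\]
These are functions of $\varphi^2$. In Corollary \ref{cor}, convergence means Hausdorff convergence of $F\cup\partial D$ to $A\cup\partial D$ and vague convergence of $\nu^\eps$ to $\nu$.

We need three known facts. They hold for any finite set of sites and any positive boundary values.

\medbreak\noindent{\bf Markov property} \cite{Lup}. Given $\mathcal A$ and the field on it, $\varphi$ is a GFF with zero boundary values in the complement of $\mathcal A$. Let $G'$ be its covariance on $V$. Let $F^+$ consist of $F$ and the neighbours in $V$ of $F\cup\partial V$. Then $G_{F^+}\le G'\le G_F$ as quadratic forms, and
\begin{equation}\label{stard}
\E\big[\exp\big(-\la a,h\ra-\tfrac12\la h,(G-G')h\ra\big)\big]=e^{-\la u^\eps,h\ra},\qquad h\in\R^V.
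\end{equation}

\medbreak\noindent{\bf Size-biasing} \cite{Eis}. Let $X$ be an independent Brownian motion on the metric graph, started at $z\in V$ and stopped at its hitting time $\tau$ of $\partial V$. Let $\ell$ be its local time, normalised by $\E[\ell_y]=G(z,y)$. For every functional $H\ge0$,
\begin{equation}\label{spine}
\E[a_zH(\varphi^2)]=\E[u(X_\tau)H(\varphi^2+2\ell)].
\end{equation}
Indeed, the components that avoid $\partial V$ have symmetric signs given $\varphi^2$, so $a_z$ may be replaced by $\varphi_z$. For $H=\exp(-\frac12\sum_jk_j\varphi_{y_j}^2)$, both sides then equal $\E[H(\varphi^2)]\,\E[u(X_\tau)\exp(-\sum_jk_j\ell_{y_j})]$ by the Feynman--Kac formula. Almost surely, the set $\{\ell>0\}$ is connected, contains all the sites of $V$ visited by $X$, and has $X_\tau$ in its closure.

\medbreak\noindent{\bf Loops} (\cite{Lup} and \cite[Section 2.3]{ALS2}). The field $\varphi^2/2$ has the law of the occupation field of two independent Poisson processes. One is the loop soup of intensity $1/2$, which alone gives half the square of the GFF with zero boundary values. The other consists of excursions from $\partial V$ to $\partial V$, with an intensity that is quadratic in the boundary values. In particular, given disjoint lattice cubes, one can arrange that $\varphi^2\ge\sum_j\varphi_j^2$, where the $\varphi_j$ are independent GFFs in these cubes with zero boundary values.

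\subsection{Typical points have enough mass}
Let $Q$ be a lattice cube whose side $r$ is a multiple of $4\eps$. Let $Q'$ be the set of sites in the concentric cube of side $r/2$. Start $X$ at a uniform site of $Q'$ and stop it on $\partial Q$. Let $\varphi_0$ be an independent GFF in $Q$ with zero boundary values. Put $Z=(\varphi_0^2+2\ell)^{1/2}$, and let $\mathcal C$ be the component of $\{Z>0\}$ containing $X_0$.

\begin{lema}\label{cube}
There is an absolute constant $c_0>0$ such that
\[\P\Big(\eps^3\sum_{y\in\mathcal C\cap Q'}Z_y\ge c_0r^{5/2}\Big)\ge c_0.\]
\end{lema}

\begin{proof}
By scaling we may take $r=1$. In this proof $G$ refers to $Q$. Let $g$ be the uniform probability density on $Q'$ and put $m=\la Z\1_{\mathcal C},g\ra$. For a set of sites $F$, put $t(F)=\la g,(G-G_F)g\ra$. This is increasing in $F$ and bounded by $C$.

Let $F_X$ be the set of interior sites visited by $X$. Since $G_{F_X}\ell=0$, the Cauchy--Schwarz inequality for the form $G-G_{F_X}$ gives $t(F_X)\ge\la\ell,Gg\ra^2/\la\ell,G\ell\ra$. We have $\E[\ell]=Gg$ and $\E[\ell_x\ell_y]=((Gg)_x+(Gg)_y)G(x,y)$. Therefore $\E\la\ell,Gg\ra=\|Gg\|^2\ge c$, and $\E\la\ell,G\ell\ra\le C$ by \eqref{l2}. A second application of Cauchy--Schwarz gives
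\begin{equation}\label{cap}
\E[t(F_X)]\ge c.
\end{equation}

Now consider the first passage set in $Q$ with constant boundary value $b>0$. By \eqref{stard}, $\E[1-e^{-t(F)/2}]\le b$, so $\E[t(F)]\le Cb$. Hence, for every $\eta>0$,
\[\E\big[\la a,g\ra\,t(F)\,\1_{\{\la a,g\ra\le\eta\}}\big]\le C\eta b.\]
Average \eqref{spine} over $z$ with density $g$. The first passage set computed from $\varphi^2+2\ell$ contains $F_X$. Writing $m_b$ for the value of $\la a,g\ra$ computed from $\varphi^2+2\ell$, we get
\[\E[t(F_X)\1_{\{m_b\le\eta\}}]\le C\eta.\]

Keep $\eps$ fixed and let $b\to0$, using the same loop soup for $\varphi$ and $\varphi_0$. The components of $\{\varphi_0\ne0\}$ that contain a site are finitely many, and lie at positive distance from $\partial Q$. So with probability tending to one, no excursion meets them, and then $m_b=m$. Thus $\E[t(F_X)\1_{\{m\le\eta\}}]\le C\eta$. For small $\eta$, comparison with \eqref{cap} gives $\P(m>\eta)\ge c$.
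\end{proof}

Given $\eta>0$, call a site $z$ \emph{$n$-bad} if $d(z,D^c)\ge2^{-n}$ and the inequality
\[\nu^\eps(B(z,2^{-k}))\ge\eta2^{-5k/2}\]
holds for fewer than $n/2$ integers $k\in(n,2n]$.

\begin{lema}\label{bad}
There is $\eta>0$ such that, for all small $\eps$ and all $n\ge1$ with $4^{-n}\ge\sqrt\eps$,
\[\E\big[\nu^\eps(\{z:z\text{ is $n$-bad}\})\big]\le C2^{-57n}.\]
\end{lema}

\begin{proof}
By \eqref{spine}, it suffices to show that $z$ is $n$-bad for the configuration $\varphi^2+2\ell$ with probability at most $2^{-57n}$, where $X$ starts at $z$.

Fix a large integer $J$. For $k\in(n,2n]$ and $1\le i\le J$, let $\tau_{k,i}$ be the first time at which $X$ visits a site at supremum distance at least $2^{-k-1}(1+(i-\frac12)/J)$ from $z$. Choose a multiple $r_k$ of $4\eps$ between $2^{-k}/(16J)$ and $2^{-k}/(8J)$. Place a lattice cube $Q_{k,i}$ of side $r_k$ with an independent random shift, so that $X(\tau_{k,i})$ is uniform in $Q'_{k,i}$. These cubes lie in disjoint shells around $z$, and $Q_{k,i}\subset B(z,2^{-k})$.

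Consider the piece of $X$ from time $\tau_{k,i}$ until it reaches $\partial Q_{k,i}$, together with the loops inside $Q_{k,i}$. Seen from their cubes, these data are independent for different $(k,i)$, by the strong Markov property and the Poisson property. They are distributed as in Lemma \ref{cube}. The corresponding component $\mathcal C$ meets $\{\ell>0\}$, so it is part of the first passage set of $\varphi^2+2\ell$.

Take $\eta=c_0(16J)^{-5/2}$. The inequality at scale $k$ can fail only if the event of Lemma \ref{cube} fails in all $J$ cubes of that scale. So the probability that $z$ is $n$-bad is at most $2^n(1-c_0)^{Jn/2}$. This is at most $2^{-57n}$ for large $J$.
\end{proof}

\subsection{All points have enough mass}

\begin{lema}\label{all}
Let $n_0$ be a large power of two. For small $\eps$, the following holds with probability at least $1-C2^{-n_0}-C\eps$. For every $y\in F$ with $d(y,D^c)\ge2^{1-n_0}$, and every power of two $n\ge n_0$ with $4^{-n}\ge\sqrt\eps$,
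\begin{equation}\label{good}
\#\big\{k\in(n,2n]:\nu^\eps(B(y,2^{1-k}))\ge\eta2^{-5k/2}\big\}\ge n/2.
\end{equation}
\end{lema}

\begin{proof}
With the stated probability, two things happen. First, for each such $n$, the $n$-bad sites have total mass smaller than $2^{-56n}$. This follows from Lemma \ref{bad} and Markov's inequality. Second, $|\varphi_x|\ge\eps^4$ for all $x\in V$, because each $\varphi_x$ has a density bounded by $C$.

On this event, we prove by downward induction on $n$ that
\begin{equation}\label{ind}
\nu^\eps(B(y,4^{-n}))\ge2^{-56n}.
\end{equation}
For the largest $n$ we have $\eps>2^{-8n}$, so the site $y$ alone has mass at least $\eps^7>2^{-56n}$. Suppose that \eqref{ind} holds for $n$. Then $B(y,4^{-n})$ contains a site $z$ that is not $n$-bad, and $d(z,D^c)\ge2^{-n}$. Since $B(z,2^{-k})\subset B(y,2^{1-k})$ for $k\le2n$, we obtain \eqref{good}. In particular,
\[\nu^\eps(B(y,2^{-n}))\ge\eta2^{-5n}\ge2^{-28n},\]
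which is \eqref{ind} for $n/2$.
\end{proof}

\subsection{Passing to the limit}\label{limit}

\medbreak\noindent{\bf Tightness.}
The function $Ia$ is a conditional expectation of $I\varphi$, whose covariance is $IGP\le G_D$. Hence
\[\E\|G_D^{3/8}Ia\|^2\le C+\tr G_D^{7/4}<\infty.\]
The norm of $H^{-1}(D)$ is $\|G_D^{1/2}\cdot\|$ and $G_D^{1/8}$ is compact, so $Ia$ is tight in $H^{-1}(D)$. Also, $\E\|a\|^2\le C/\eps$.

Take any sequence $\eps\to0$. After passing to a subsequence and using Skorokhod's representation, we may assume that almost surely
\[F\cup\partial D\to A\cup\partial D,\qquad Ia\to\nu\text{ in }H^{-1}(D),\qquad\eps\|a\|\to0.\]
Here $A$ is closed in $D$ and $\nu$ is a positive measure carried by $A$. Both $Ia\,dx$ and $\nu^\eps$ converge vaguely to $\nu$. Jensen's inequality on the lattice and Fatou's lemma give \eqref{subg}.

\medbreak\noindent{\bf The mass fills the set.}
With probability at least $1-C2^{-n_0}$, the event of Lemma \ref{all} occurs for infinitely many $\eps$ in the sequence. By the Borel--Cantelli lemma, this is almost surely the case for all large $n_0$.

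Let $x\in A$ and approximate it by points $y\in F$. Given $n$, pass to a subsequence along which the set of scales in \eqref{good} is constant. Since the balls are closed, \eqref{good} holds for $\nu$ and $x$. This is true for every large power of two $n$. So $A$ is the support of $\nu$, and the block of scales corresponding to $n$ contributes at least $c\sqrt n$ to the series \eqref{wiener}. By Lemma \ref{criterion}, $\nu$ fills $A$.

\medbreak\noindent{\bf The set is local.}
Let $f\in C_c^+$. We claim that $\la Pf,G'Pf\ra\to G_{D\setminus A}(f,f)$. It suffices to bound $G_{F^+}$ from below and $G_F$ from above.

A smooth function with compact support in $D\setminus A$ vanishes on $F^+$ for small $\eps$. Using such functions in the variational formula gives $\liminf\la Pf,G_{F^+}Pf\ra\ge G_{D\setminus A}(f,f)$.

For the upper bound, put $w_\eps=IG_FPf\ge0$. These functions are bounded in $H_0^1(D)$, and
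\[\la Pf,G_FPf\ra=2(f,w_\eps)-\|\nabla w_\eps\|^2.\]
Since $a$ is supported on $F$, we have $\la G_FPf,a\ra=0$. So \eqref{removeM} gives
\[(w_\eps,Ia)=\la(M-1)G_FPf,a\ra=O(\eps\|a\|)\to0.\]
Thus every weak limit $w$ of $w_\eps$ satisfies $w\ge0$ and $\int w\,d\nu=0$. By Lemma \ref{penal}, $w\in H_0^1(D\setminus A)$. Now \eqref{var} gives $\limsup\la Pf,G_FPf\ra\le G_{D\setminus A}(f,f)$, and the claim follows.

By bounded convergence, \eqref{stard} with $h=Pf$ becomes \eqref{star} in the limit. Given $(A,\nu)$, sample a GFF $\Gamma^A$ in $D\setminus A$ and set $\Gamma=\nu-u+\Gamma^A$. Then $\Gamma$ is a GFF in $D$, and $A$ is a first passage set of $\Gamma+u$. This proves Theorem \ref{main}(1).\qed

\section{The field determines the law of the set (proof of (2))}\label{unique}

Fix $f,g\in C_c^+$ and parameters $\gamma,K\ge1$, and write $h=Pf$. The constants $C_\gamma$ may depend on $\gamma$, but not on $\eps$, $K$, $A$ or $\nu$.

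\subsection{Exploring a field through noise}
Let $\psi\in\R^V$. Let $(B_x)_{x\in V}$ be independent Brownian motions with variance $\eps^{-3}$ per unit time, independent of $\psi$. We only have access to the observations
\[\sigma_x(t)=t\psi_x+B_x(t),\qquad0\le t\le K.\]
The state of the exploration is a vector $v\in\R_+^V$. It determines an observation time $\kappa$ and a remaining source $s$ by
\begin{equation}\label{state}
\kappa=\min(\gamma v,K),\qquad s=h-\sigma(\kappa)-(L+\kappa)v,
\end{equation}
where $\sigma(\kappa)_x=\sigma_x(\kappa_x)$.

Start from $v=0$, so that $s=h\ge0$. Visit the sites of $V$ repeatedly, in a fixed cyclic order. When visiting $x$, increase $v_x$ at unit speed until $s_x=0$. This can only increase the other coordinates of $s$, so $s\ge0$ at all times. Therefore
\begin{equation}\label{apriori}
v\le G(h+\sigma^*),\qquad\text{where }\sigma_x^*=\max_{t\le K}|\sigma_x(t)|.
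\end{equation}
So each visit ends, and $v$ increases to a finite limit $v^\infty$. Each coordinate of $s$ vanishes infinitely often, so $s=0$ in the limit.

The procedure does not use the law of $\psi$. The next lemma says that it nevertheless detects a set on which $\psi$ is pinned to positive values.

\begin{lema}\label{sandwich}
Let $F\subset V$, and let $a\in\R_+^V$ be supported on $F$. Suppose that $\psi$ is Gaussian with mean $a-G_Fh$ and covariance $G_F$. Then, at every site, $\E[(v^\infty)^2]\le C_\gamma$ and
\[G_Fh\le\E[v^\infty]\le(L+\gamma a)^{-1}h+C_\gamma/K.\]
\end{lema}

\begin{proof}
Let $(\mathcal F_t)$ be the filtration of the exploration. Thus $\mathcal F_t$ contains each $\sigma_x$ up to the current value of $\kappa_x$. We compute up to the end of a given number of visits, and then let this number tend to infinity. For fixed $\eps$, the bound \eqref{apriori} justifies this passage to the limit and all uses of optional stopping.

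\medbreak\noindent\emph{The conditional mean.}
By Girsanov's theorem and the strong Markov property, the likelihood of the observations in $\mathcal F_t$ is
\[\exp\big(\la\psi,\sigma(\kappa)\ra-\tfrac12\la\psi,\kappa\psi\ra\big).\]
On $F$ we have $\psi=a$. Off $F$, the prior density is proportional to $\exp(-\frac12\la\psi,L\psi\ra-\la h,\psi\ra)$, with $L$ restricted to $V\setminus F$. By Bayes' formula,
\[\E[\psi\mid\mathcal F_t]=a-w,\qquad w=G_{F,\kappa}(h-\sigma(\kappa))=G_{F,\kappa}\big((L+\kappa)v+s\big).\]
The off-diagonal entries of $L$ are non-positive and $v\ge0$, so $G_{F,\kappa}(L+\kappa)v\le v$. Hence
\begin{equation}\label{wle}
w\le v+G_{F,\kappa}s.
\end{equation}
The process $w$ is a martingale started from $G_Fh$, and $s\to0$. This gives $G_Fh\le\E[v^\infty]$.

\medbreak\noindent\emph{A comparison process.}
While the site $x$ is being visited, the innovation decomposition of the observation reads
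\[d\sigma_x=(a_x-w_x)\,d\kappa_x+dW.\]
Here $W$ is a continuous $(\mathcal F_t)$-martingale whose bracket increases by $\eps^{-3}d\kappa_x$. For $\theta\in\{0,\gamma\}$, put
\[R=(L+\kappa+\theta a)^{-1},\qquad N=v+Rs.\]
Then $N\ge v\ge0$ and $N\to v^\infty$. By \eqref{mono} and \eqref{wle}, we also have $N\ge w$.

Let $e_x$ be the indicator vector of $x$. During the visit to $x$,
\begin{gather*}
ds=-e_x(d\sigma_x+v_x\,d\kappa_x)-(L+\kappa)e_x\,dv_x,\\
(dR)s=-Re_x\,(Rs)_x\,d\kappa_x,\qquad R(L+\kappa)e_x=e_x-\theta a_xRe_x.
\end{gather*}
Since $R$ has finite variation, these identities combine to give
\begin{equation}\label{key}
dN=Re_x\Big[a_x(\theta\,dv_x-d\kappa_x)-(N_x-w_x)\,d\kappa_x-dW\Big].
\end{equation}

\medbreak\noindent\emph{The second moment.}
Take $\theta=0$. The drift in \eqref{key} is non-positive, so $N$ is a non-negative supermartingale. In particular $\E[v^\infty]\le Gh\le C$. By It\^o's formula, $R\le G$ and \eqref{l2},
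\[\E[(v_y^\infty)^2]\le(Gh)_y^2+\eps^3\sum_xG(y,x)^2\,\gamma\,\E[v_x^\infty]\le C_\gamma.\]

\medbreak\noindent\emph{The upper bound.}
Take $\theta=\gamma$, and put $R_0=(L+\gamma a)^{-1}$, so that $R\le R_0$. We have $\gamma\,dv_x-d\kappa_x=\gamma\,d(v_x-K/\gamma)^+$. Dropping the second term of \eqref{key} gives
\[\E[v^\infty]\le R_0h+R_0\big(\gamma a\,\E[(v^\infty-K/\gamma)^+]\big).\]
Since $L1\ge0$, we have $R_0(\gamma a)\le1$. The last term is therefore at most $(\gamma/K)\max_x\E[(v_x^\infty)^2]\le C_\gamma/K$.
\end{proof}

\subsection{Exploring the continuum field}
Given a continuum field $\phi$, run the exploration with $\psi=P\phi$. Define
\[\Psi(\phi)=\E_B\big[\min(\la Pg,v^\infty\ra,K)\big],\]
where the expectation is over the Brownian motions only. This is a bounded functional of $\phi$, which depends on $D,f,g,\gamma,K$ and $\eps$.

\begin{prop}\label{estimator}
Let $A$ be a deterministic closed set, $\nu$ a positive Radon measure carried by $A$, and $U=D\setminus A$. Put $\Delta_\gamma=Q_\gamma(f)-G_U(f,f)$. Then every limit point, as $\eps\to0$, of $\E[\Psi(\nu+\Gamma^A-G_Uf)]$ lies between
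\[G_U(f,g)-C_\gamma/K\qquad\text{and}\qquad G_U(f,g)+C\sqrt{\Delta_\gamma}+C_\gamma/K.\]
\end{prop}

\begin{proof}
Let $F=V\setminus V(U)$ and $a=P\nu$. Then $a\ge0$, and $a$ is supported on $F$. The vector $P(\nu+\Gamma^A-G_Uf)$ is Gaussian with mean $a-PG_Uf$ and covariance $PG_UI$. We compare it with the vector of Lemma \ref{sandwich}, which has mean $a-G_Fh$ and covariance $G_F$.

The paths $\sigma_x$ are obtained from their endpoints by adding independent Brownian bridges. Moreover, $\sigma(K)/K$ is the sum of $\psi$ and an independent centred Gaussian vector with covariance $K^{-1}$. By Lemmas \ref{fem} and \ref{tv}, the two laws of $\sigma(K)/K$ are at total variation distance $o(1)$ as $\eps\to0$. The measure $\nu$ contributes equally to both means, so its roughness plays no role.

We may therefore compute the limit points using the vector of Lemma \ref{sandwich}. For that vector, the second moment bound shows that removing the truncation in $\Psi$ changes the expectation by at most $C_\gamma/K$. The lower bound follows, since $\la Pg,G_Fh\ra\to G_U(f,g)$.

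For the upper bound, let $R_0=(L+\gamma a)^{-1}$. As quadratic forms, $0\le R_0-G_F\le G$. Hence
\[\la Pg,(R_0-G_F)h\ra\le G_D(g,g)^{1/2}\big(\la h,R_0h\ra-\la h,G_Fh\ra\big)^{1/2}.\]
Finally, $\la v,av\ra=\int I(v^2)\,d\nu\ge\int(Iv)^2d\nu$ for every $v\in\R^V$. So
\[\la h,R_0h\ra=\max_v\big\{2(f,Iv)-\|\nabla Iv\|^2-\gamma\la v,av\ra\big\}\le Q_\gamma(f).\]
Since $\la h,G_Fh\ra\to G_U(f,f)$, the upper bound follows.
\end{proof}

\subsection{Conclusion}\label{concl}

\begin{proof}[Proof of Theorem \ref{mix}]
For a measure $\nu$ with support $A$ and $U=D\setminus A$, put
\[\Phi_f(\nu)=\E_\nu[e^{-\phi(f)}]=\exp\big(-\nu(f)+\tfrac12G_U(f,f)\big).\]
For $f\in C_c^+$, this is bounded uniformly in $\nu$. By the Cameron--Martin formula,
\begin{align}
\E_\nu[e^{-\phi(f)}\Psi(\phi)]&=\Phi_f(\nu)\,\E[\Psi(\nu+\Gamma^A-G_Uf)],\label{cm1}\\
\E_\nu[e^{-\phi(f)}\phi(g)]&=\Phi_f(\nu)\,\big(\nu(g)-G_U(f,g)\big).\label{cm2}
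\end{align}
The two mixtures are equal, so each left-hand side has the same integral under $\pi$ and $\pi'$.

Integrate \eqref{cm1} and let $\eps\to0$. As $0\le\Psi\le K$, we may apply Fatou's lemma in both directions, together with Proposition \ref{estimator}. Then let $K\to\infty$. We get
\begin{equation}\label{oneside}
\int\Phi_f\,G_U(f,g)\,d\pi\le\int\Phi_f\,\big(G_U(f,g)+C\sqrt{\Delta_\gamma}\big)\,d\pi'.
\end{equation}
We have $\Delta_\gamma\le G_D(f,f)$, and $\Delta_\gamma\to0$ by Lemma \ref{penal}. Let $\gamma\to\infty$, and then exchange the roles of $\pi$ and $\pi'$. This shows that $\Phi_f\,G_U(f,g)$ has the same integral under both measures. Adding the integral of \eqref{cm2}, we find that
\[\int\Phi_f(\nu)\,\nu(g)\,\pi(d\nu)=\int\Phi_f(\nu)\,\nu(g)\,\pi'(d\nu)\qquad\text{for all }f\in C_c^+.\]

This says that the measures $\nu(g)\pi(d\nu)$ and $\nu(g)\pi'(d\nu)$ also have the same mixture. They satisfy all the hypotheses of the theorem, so the argument can be repeated. By induction, $\nu(g)^k\pi(d\nu)$ and $\nu(g)^k\pi'(d\nu)$ have the same mixture for every $k$, and in particular the same total mass.

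Thus $\nu(g)$ has the same moments under $\pi$ and $\pi'$. It has an exponential moment, so it has the same distribution. Since $g\in C_c^+$ is arbitrary, $\pi$ and $\pi'$ have the same Laplace functional, and hence $\pi=\pi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(2)}]
Let $\pi$ be the law of the mass of a first passage set. Then $\int\P_\nu\,\pi(d\nu)$ is the law of $\Gamma+u$, and \eqref{subg} provides the exponential moments. By Theorem \ref{mix}, $\pi$ is uniquely determined. The set $A$ is the support of $\nu$, and the conditional law of $\Gamma+u$ given $\nu$ is $\P_\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Kelvin transform $w\mapsto(|\Theta'|^{-1/2}w)\circ\Theta^{-1}$ preserves harmonic functions. For every open $U\subset D$, it maps the GFF in $U$ to the GFF in $\Theta(U)$. It acts on measures by $\nu\mapsto\Theta_*(|\Theta'|^{5/2}\nu)$. M\"obius maps also preserve polar sets and regular points. So the image satisfies Definition \ref{def}, which gives (1). For (2), we showed in Section \ref{limit} that every sequence $\eps\to0$ has a subsequence along which the limit is a first passage set.
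\end{proof}

\section{The set determines its mass (proof of Theorem \ref{content})}\label{mass}

This section uses only the identity \eqref{star}. Let $\rho_{x,r}$ be a smooth radial probability density centred at $x$, supported in the Euclidean ball of radius $r$.

\medbreak\noindent{\bf The set has zero volume.}
Fix $x\in D$. Taking $f=\lambda\rho_{x,r}$ in \eqref{star} gives
\[\E\big[\exp\big(-\tfrac12\lambda^2T(\rho_{x,r},\rho_{x,r})\big)\big]\ge e^{-\lambda u(x)}.\]
Let $r\to0$ and then $\lambda\to0$. We see that the event $\{T(\rho_{x,r},\rho_{x,r})\to\infty\}$ has probability zero.

Suppose that $x$ is a density point of $A$, and put $\beta=\1_{A\cap B(x,r)}$. Since $G_{D\setminus A}\beta=0$, the Cauchy--Schwarz inequality gives
\[T(\rho_{x,r},\rho_{x,r})\ge G_D(\beta,\rho_{x,r})^2/G_D(\beta,\beta)\ge c/r\]
for small $r$. So $x$ is almost surely not a density point of $A$. By Fubini's theorem, $A$ has zero Lebesgue measure, and $\P(x\in A)=0$ for almost every $x$.

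\medbreak\noindent{\bf Point sources.}
The kernel $T$ is non-negative and harmonic off $A$ in each variable. For $x\notin A$, put
\[T_x=T(x,x)=\frac1{4\pi}\Big(\frac1{R_{D\setminus A}(x)}-\frac1{R_D(x)}\Big),\qquad\xi_x=e^{-\lambda^2T_x/2}.\]
Apply \eqref{star} to $\lambda\rho_{x,r}$, to $\lambda\rho_{x,r}+\lambda\rho_{y,r}$ and to $\lambda\rho_{x,r}+tg$, and let $r\to0$. In the third case, also differentiate at $t=0^+$. For almost all $x$ and $y$, we obtain
\begin{gather*}
\E[\xi_x]=e^{-\lambda u(x)},\qquad\E\big[\xi_x\xi_ye^{-\lambda^2T(x,y)}\big]=\E[\xi_x]\,\E[\xi_y],\\
\E\big[(\nu(g)+\lambda(Tg)(x))\,\xi_x\big]=(u,g)\,\E[\xi_x].
\end{gather*}
The first identity says that $T_x$ is distributed as the hitting time of $u(x)$ by standard Brownian motion. The other two give
\[\Cov(\xi_x,\xi_y)\le\lambda^2\,\E[T(x,y)],\qquad\Cov(\nu(g),\xi_x)=-\lambda\,\E[(Tg)(x)\,\xi_x].\]

Now put $Y_\lambda=\lambda^{-1}\int g(x)(1-\xi_x)\,dx$. As $\lambda\to0$,
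\[\E[Y_\lambda]\to(u,g),\qquad\Var Y_\lambda\le\E[T(g,g)],\qquad\Cov(Y_\lambda,\nu(g))\to\E[T(g,g)].\]
The decomposition $\Gamma+u=\nu+\Gamma^A$ shows that $\E[\nu(g)]=(u,g)$ and $\Var\nu(g)=\E[T(g,g)]$. Therefore $Y_\lambda\to\nu(g)$ in $L^2$.

\medbreak\noindent{\bf A Tauberian argument.}
Let $m(t)=\int g(x)\1_{\{T_x>t\}}dx$, which is non-increasing in $t$. For $q>0$ and $\lambda^2=2q/t$,
\[\int_0^\infty e^{-qs}\sqrt t\,m(ts)\,ds=\sqrt{2/q}\;Y_\lambda.\]
Every sequence $t\to\infty$ has a subsequence along which the right-hand side converges almost surely to $\sqrt{2/q}\,\nu(g)$, for all rational $q>0$. This limit is the Laplace transform of $s\mapsto\sqrt{2/(\pi s)}\,\nu(g)$. By the continuity theorem for Laplace transforms and the monotonicity of $m$, we get $\sqrt{\pi t/2}\,m(t)\to\nu(g)$ along the subsequence. So this convergence holds in probability as $t\to\infty$.

Finally, $1/R_D$ is bounded on the support of $g$. Hence the integral in Theorem \ref{content} lies between $m(t)$ and $m(t-C)$, where $t=1/(4\pi r)$. Since $\sqrt{\pi t/2}=1/\sqrt{8r}$, the theorem follows.\qed

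\section{Some comments about the axioms}

\noindent{\bf The role of condition (c).}
In the proof of uniqueness, (c) is used only to show that $\Delta_\gamma\to0$. Without it, one inequality survives. Let $A'$ be any local set such that $\Gamma_{A'}+u$ is a positive measure carried by $A'$, and let $A$ be the first passage set. Apply \eqref{oneside} with $A'$ on the left and $A$ on the right, and let $\gamma\to\infty$. Then replace $f$ by $tf$, divide by $t$ and let $t\to0$. This gives
\[\E[G_{D\setminus A'}(f,g)]\le\E[G_{D\setminus A}(f,g)]\qquad\text{for all }f,g\in C_c^+.\]
So among all these local sets, the first passage set is the one that Brownian paths are least likely to hit. We do not know whether (c) follows from (a) and (b).

\medbreak\noindent{\bf Other dimensions.}
Our proof of uniqueness uses the square integrability of the Green's function twice: in Lemma \ref{fem}, and in the second moment bound of Lemma \ref{sandwich}. Square integrability fails for $d\ge4$. We expect Theorem \ref{main} to hold for $d=4$ and $d=5$, but we have not proved it. The comparison \eqref{key} is valid on any finite network, so what is missing is the transfer to the continuum in Proposition \ref{estimator}.

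\medbreak\noindent{\bf The other clusters.}
We have characterised the union of the clusters attached to the boundary. We have not characterised the whole collection of clusters, nor the gluing relation of \cite{CD2}. Clusters away from the boundary carry both signs, whereas the positivity of $\nu$ is essential in \eqref{key}. It would be interesting to know whether the Markov property and the independence of the signs determine their joint law.

\begin{thebibliography}{ALS20b}

\bibitem[AH96]{AH}
D.~R. Adams and L.~I. Hedberg.
\emph{Function spaces and potential theory}. Springer, 1996.

\bibitem[ALS20a]{ALS1}
J.~Aru, T.~Lupu and A.~Sep\'ulveda.
First passage sets of the 2D continuum Gaussian free field.
\emph{Probab. Theory Related Fields}, 176:1303--1355, 2020.

\bibitem[ALS20b]{ALS2}
J.~Aru, T.~Lupu and A.~Sep\'ulveda.
The first passage sets of the 2D Gaussian free field: convergence and isomorphisms.
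\emph{Comm. Math. Phys.}, 375, 2020. arXiv:1805.09204.

\bibitem[CD25]{CD1}
Z.~Cai and J.~Ding.
Separation and cut edge in macroscopic clusters for metric graph Gaussian free fields.
arXiv:2510.20516, 2025.

\bibitem[CD26]{CD2}
Z.~Cai and J.~Ding.
Scaling limit of critical loop soup clusters in three, four, and five dimensions.
arXiv:2609.08702, 2026.

\bibitem[DPR26]{DPR}
A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez.
Fractal dimension of critical Gaussian free field sign clusters.
arXiv:2610.03703, 2026.

\bibitem[Eis95]{Eis}
N.~Eisenbaum.
Une version sans conditionnement du th\'eor\`eme d'isomorphisme de Dynkin.
In \emph{S\'eminaire de Probabilit\'es XXIX}. Springer, 1995.

\bibitem[Eld13]{Eld}
R.~Eldan.
Thin shell implies spectral gap up to polylog via a stochastic localization scheme.
\emph{Geom. Funct. Anal.}, 23, 2013.

\bibitem[FLP10]{FLP}
A.~Fey, L.~Levine and Y.~Peres.
Growth rates and explosions in sandpiles.
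\emph{J. Stat. Phys.}, 138, 2010.

\bibitem[FOT11]{FOT}
M.~Fukushima, Y.~Oshima and M.~Takeda.
\emph{Dirichlet forms and symmetric Markov processes}. De Gruyter, second edition, 2011.

\bibitem[LPZ14]{LPZ}
S.~P. Lalley, E.~A. Perkins and X.~Zheng.
A phase transition for measure-valued SIR epidemic processes.
\emph{Ann. Probab.}, 42, 2014.

\bibitem[Lup16]{Lup}
T.~Lupu.
From loop clusters and random interlacements to the free field.
\emph{Ann. Probab.}, 44(3):2117--2146, 2016.

\bibitem[LW18]{LW}
T.~Lupu and W.~Werner.
The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph.
\emph{Probab. Theory Related Fields}, 171, 2018.

\bibitem[Myt98]{Myt}
L.~Mytnik.
Uniqueness for a mutually catalytic branching model.
\emph{Probab. Theory Related Fields}, 112, 1998.

\bibitem[Sep17]{Sep}
A.~Sep\'ulveda.
On thin local sets of the Gaussian free field.
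arXiv:1702.03164, 2017.

\bibitem[SS13]{SS}
O.~Schramm and S.~Sheffield.
A contour line of the continuum Gaussian free field.
\emph{Probab. Theory Related Fields}, 157:47--80, 2013.

\bibitem[Wer20]{W1}
W.~Werner.
On clusters of Brownian loops in $d$ dimensions.
arXiv:2002.11487, 2020.

\bibitem[Wer25]{W2}
W.~Werner.
A switching identity for cable-graph loop soups and Gaussian free fields.
Preprint, 2025.

\end{thebibliography}

\end{document}
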